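\documentclass{amsart}
\usepackage{amssymb}
\allowdisplaybreaks[4]

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\pa}{\partial}
\newcommand{\ra}{\rightarrow}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\del}{\delta}
\newcommand{\na}{\nabla}
\newcommand{\al}{\alpha}
\newcommand{\ka}{\kappa}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}

\title[Strong Convergence without Convexity]{Strong Convergence to the Homogenized Limit of Lattice Fields without Convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
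\keywords{Euclidean field theory, homogenization, reflection positivity, Gaussian free field}
\subjclass{82B20, 81T08, 60F05, 60G60}

\begin{document}

\begin{abstract}
Consider a gradient field on $\Z^d$, $d\ge 2$, with an even nearest neighbor potential $V$. For uniformly convex $V$ the two point function is an averaged Green's function, and homogenization shows that the field is Gaussian at large scales. In this paper the convexity assumption is removed. For every continuous $V$ of faster than logarithmic growth, an ergodic Gibbs state is constructed which is localized when $d\ge3$ and whose scaling limit is a multiple of the Gaussian free field. Point-wise asymptotics of the two point function are also obtained. The limit is non-degenerate for all polynomial potentials and for the dipole gas at every activity. The same method gives the spin wave asymptotics of the $O(N)$ model throughout its ordered phase, and the asymptotic rotation invariance in Fourier space of the critical Ising two point function.
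\end{abstract}

\maketitle

\section{Introduction.}
Let $d\ge 2$ and let $V:\R\ra\R$ be a continuous function such that
\be\label{A1}
V(-t)=V(t), \qquad \lim_{|t|\ra\infty} V(t)/\log|t|=\infty .
\ee
We study fields $\phi:\Z^d\ra\R$ with the formal distribution
\be\label{B1}
\exp\Big[-\sum_{x\in\Z^d}\sum_{j=1}^d V(\na_j\phi(x))\Big]\prod_{x\in\Z^d}d\phi(x)\big/{\rm normalization},
\ee
where $\na_j\phi(x)=\phi(x+\e_j)-\phi(x)$. A {\it gradient Gibbs state} is a probability measure on fields modulo constants whose conditional law in any finite set, given the field outside, is determined by (\ref{B1}). Expectation is written $\langle\cdot\rangle$. We also allow integer valued fields, for which $d\phi(x)$ is counting measure.

Suppose first that $V''$ lies between two positive constants. The Helffer-Sj\"ostrand formula then represents the two point function of the real valued field as the averaged Green's function of a divergence form equation with random coefficients $V''(\na_j\phi)$. By homogenizing this equation Naddaf and Spencer \cite{ns} proved that for $f\in C_c^\infty(\R^d,\R^d)$,
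\be\label{C1}
X_L(f)=L^{-d/2}\sum_{x\in\Z^d}f(x/L)\cdot\na\phi(x)\ \Longrightarrow\ N\big(0,\ \ka\|{\rm div} f\|_{-1}^2\big)\quad{\rm as \ }L\ra\infty .
\ee
Here $\|g\|_{-1}^2=(g,(-\Delta)^{-1}g)$ and $1/\ka$ is the homogenized coefficient. Conlon and Spencer \cite{cs} showed that in certain strongly mixing environments the averaged Green's function of an elliptic equation, and its first two differences, converge {\it point-wise} to their homogenized limits. Conlon and Fahim \cite{cf} carried this over to parabolic equations, and so to the two point function of (\ref{B1}).

When $V$ is not convex the equation is not elliptic, and even the size of the fluctuations is in question. The problem of showing for general $V$ that they are bounded in $d\ge3$ goes back to Brascamp, Lieb and Lebowitz \cite{bll}. Our first theorem gives both this bound and the Gaussian limit.

\begin{theorem}\label{T1}
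Let $d\ge2$, let $V$ satisfy (\ref{A1}), and let the field be real or integer valued. There is an ergodic gradient Gibbs state, invariant under the symmetries of $\Z^d$ and with all moments of $\na\phi$ finite, for which (\ref{C1}) holds with some $0\le\ka<\infty$. In this state
\begin{align}
\langle[\phi(x)-\phi(0)]^2\rangle&\le C\langle|\na\phi(0)|^2\rangle, && x\in\Z^d, \ d\ge3,\label{D1}\\
\langle[\phi(x)-\phi(0)]^2\rangle&=[\ka/\pi+o(1)]\log|x|, && |x|\ra\infty, \ d=2,\label{E1}
\end{align}
where $C$ depends only on $d$. If the field is real valued and $V$ is $C^2$ with $V''\le C'(1+|V|)$ for some constant $C'$, then $\ka>0$.
\end{theorem}

The last condition holds for every polynomial satisfying (\ref{A1}), so for double wells of any depth. It also holds for the lattice dipole gas, $V(t)=t^2/2-z\cos(\sqrt\beta\,t)$, at every activity $z\ge0$ and every $\beta>0$.

We turn to point-wise convergence. For $d\ge3$ the additive constant in $\phi$ can be fixed so that $\phi$ is stationary with spatial average zero, and we set $G(x)=\langle\phi(x)\phi(0)\rangle$. For $d=2$ we set $G(x)=-\frac12\langle[\phi(x)-\phi(0)]^2\rangle$. Let $G_0$ be the Green's function of the lattice Laplacian $\na^*\na$, normalized by $G_0(0)=0$ if $d=2$.

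\begin{theorem}\label{T2}
The state in Theorem \ref{T1} can be chosen so that the following also holds as $|x|\ra\infty$. If $d\ge3$ there are constants $b,\ka'\ge0$ with
\be\label{F1}
G(x)=\ka G_0(x)+(-1)^{x_1+\cdots+x_d}[b+\ka'G_0(x)]+o(|x|^{2-d}).
\ee
If $d\ge 2$ and $e^{-V}$ is positive definite, as it is for the dipole gas, then for every multi-index $\al$ with $d+|\al|>2$,
\be\label{G1}
\na^\al G(x)=\ka\na^\al G_0(x)+o(|x|^{2-d-|\al|}).
\ee
\end{theorem}

The proofs use only that the interaction is nearest neighbor and symmetric, so they apply to spin systems as well. The $O(N)$ model has unit spins $\om(x)\in\R^N$ and a weight $\exp[\beta\,\om(x)\cdot\om(y)]$ on each bond. Its spontaneous magnetization $m^*(\beta)$ is the right derivative of the pressure with respect to an external field at zero field. For $d\ge3$ it is positive when $\beta$ is large \cite{fss}. Spin wave theory predicts that the transverse part of the spin is then asymptotically a massless free field.

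\begin{theorem}\label{T3}
Let $d\ge3$, $N\ge2$, $m^*(\beta)>0$, and let $u\in\R^N$ be a unit vector. The $O(N)$ model has an ergodic Gibbs state with $\langle\om(0)\rangle=m^*(\beta)u$ and the following property. For each unit vector $v\perp u$ there is a finite $\ka\ge m^*(\beta)^2/\beta$ such that $\phi(x)=v\cdot\om(x)$ satisfies (\ref{G1}), and for $g\in C_c^\infty(\R^d)$,
\be\label{H1}
Y_L(g)=L^{-d/2-1}\sum_{x\in\Z^d}g(x/L)\phi(x)\ \Longrightarrow\ N\big(0,\ \ka\|g\|_{-1}^2\big).
\ee
\end{theorem}

One step of the argument remains valid at a critical point, where the limit need not be Gaussian. The following is a special case of it.

\begin{theorem}\label{T4}
Let $\hat G$ be the Fourier transform of the two point function of the critical nearest neighbor Ising model on $\Z^d$, $d\ge2$. Then $\hat G$ is continuous and positive away from $0$, and $\hat G(\xi)/\hat G(|\xi|\e_1)\ra1$ as $\xi\ra0$.
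\end{theorem}

Theorems \ref{T1}--\ref{T3} concern the states which we construct, and these have zero tilt. Nothing is claimed about other Gibbs states, which may exist \cite{bk}, or about finite volumes. In contrast to \cite{cs}, no rate of convergence is obtained.

Earlier results on non-convex potentials need a smallness or a structural hypothesis. Small perturbations of a quadratic $V$, including the dilute dipole gas, were treated by the renormalization group \cite{gk}. Moderately non-convex potentials were treated by integrating out a sublattice \cite{cd}, and mixtures of Gaussians in \cite{bs}. Recently Buchholz, Cotar and Schweiger \cite{bcs} obtained the Gaussian limit for a further class. Fluctuation bounds were proved for the dipole gas in \cite{fs}, and for classes of convex and of monotone potentials in \cite{mp,se}. For continuous spins the order of decay $|x|^{2-d}$ is studied in \cite{fss,bflls}. The exact asymptotics known to us require very low temperature \cite{bo,dw}.

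As in \cite{cs}, we first control the Fourier transform $\hat G(\xi)$ near $\xi=0$ and then return to configuration space. The place of ellipticity is taken by reflection positivity in {\it both} the coordinate planes and the diagonal planes. Aizenman and Duminil-Copin \cite{adc} used the spectral representations for these two families to prove a sliding scale infrared bound for Ising and $\phi^4$ models, and our bound (\ref{I2}) is of that kind. We show in \S2 that the two families together also force rotation invariance. The proof continues $\hat G$ to complex angles, as is done for Wightman functions in \cite{beg}. Point-wise estimates follow in \S3.

In \S4 we deduce the Gaussian limit from the asymptotics of $\hat G$ alone. This is a lattice counterpart of the Jost-Schroer-Pohlmeyer theorem \cite{po}. Our proof combines the martingale approximation of Kipnis and Varadhan \cite{kv} with an induction on dimension similar to that of Voln\'y \cite{vo}. A spectral approach to the Gaussian limit, with rotation invariance as an input, has been developed for the six vertex model in \cite{dklm}.

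It remains to find states to which this applies. The periodic cube is not reflection positive in diagonal planes, and we have neither correlation inequalities nor uniqueness with which to compare different boundary conditions. We overcome this in \S5 by attaching weakly coupled auxiliary spins to the model. Gradient fields are treated in \S6.

\section{Fourier Space Representation and Isotropy}
Let $E$ be a compact metric space and $\Om=E^{\Z^d}$. Translations $\tau_x$ and lattice reflections act on $\Om$ and on functions on $\Om$. We call the vectors $\pm\e_i$ and $\pm\e_i\pm\e_j$, $i\ne j$, {\it roots}, and write $\theta_n$ for the reflection in the plane $n^\perp$.

For each root $n$ we define a set $\mathcal R_n$ of probability measures on $\Om$. If $n=\pm\e_i\pm\e_j$, it consists of the $\theta_n$ invariant measures such that
\be\label{A2}
\langle\bar F\ \theta_nF\rangle\ge0\quad\text{for all $F\in L^2$ depending only on }\{\om(x): n\cdot x\ge0\}.
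\ee
If $n=\pm\e_i$, it consists of the measures under which the sequence of layers $(\om(x))_{x_i=k}\in E^{\Z^{d-1}}$, $k\in\Z$, has the law of $(h(Z_k))_{k\in\Z}$, for some stationary reversible Markov chain $Z$ and measurable map $h$. Conditioning on $Z_0$ shows that such a measure is $\theta_n$ invariant and satisfies (\ref{A2}).

A {\it mirror state} is a translation invariant measure which lies in every $\mathcal R_n$. It is {\it positive} if the analogue of (\ref{A2}) also holds for the planes $x_i=-1/2$.

\begin{lem}\label{L21}
Each $\mathcal R_n$ is convex and weakly closed.
\end{lem}
\begin{proof}
Only closedness for $n=\e_i$ needs proof. Take a sequence of continuous functions $E^{\Z^{d-1}}\ra[0,1]$ which separates points. Let $\mathcal T$ be the countable set of formal expressions built from them by taking products and applying a symbol $T$. For a given chain we read $T$ as the transition operator, so each $t\in\mathcal T$ defines a function $t(Z_k)\in[0,1]$. The process $\tilde Z_k=(h(Z_k),(t(Z_k))_{t\in\mathcal T})$ is stationary and reversible, and takes values in a fixed compact space. Its coordinates satisfy their defining algebraic relations, together with
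\[
\langle\, t(\tilde Z_1)\mid\tilde Z_k,\ k\le0\,\rangle=(Tt)(\tilde Z_0).
\]
All these properties pass to weak limits. Since the coordinates are closed under products and determine the state, a limit process is Markov.
\end{proof}

\begin{lem}\label{L22}
In a mirror state, if $F\in L^2$ is invariant under $\tau_{M\e_i}$ for some odd $M$, then it is invariant under all translations and all $\theta_n$. Almost every ergodic component of a (positive) mirror state is a (positive) mirror state.
\end{lem}
\begin{proof}
Approximate $F$ by local functions and translate them. This shows that $F$ is measurable with respect to every half space whose normal is not orthogonal to $\e_i$. Let $\theta$ be the reflection in a lattice translate of $n^\perp$, with $n\cdot\e_i\neq0$. Then $F-\theta F$ is odd under $\theta$ and measurable on one side of the plane, so it vanishes by (\ref{A2}). The planes $x_i=0$ and $x_i=1$ give invariance under $\tau_{2\e_i}$, hence under $\tau_{\e_i}$. The plane $x_i=x_j$ gives invariance under $\tau_{\e_j}$. The argument now applies to every root.

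It follows that conditioning on an invariant event preserves the symmetries and reflection positivity. It also preserves $\mathcal R_{\e_i}$, because a shift invariant event of a stationary chain is almost surely of the form $\{Z_k\in B \text{ for all } k\}$. By Lemma \ref{L21} the sets in question are defined by countably many linear inequalities. These hold after conditioning on any invariant event, and so for almost every component.
\end{proof}

Fix a mirror state. A {\it height function} is a real field $\phi$, defined modulo constants, with square integrable increments of the form $\phi(y)-\phi(x)=\Psi(\om(x),\om(y))$ for one Borel function $\Psi$. Any bounded measurable function of $\om(x)$ is an example.

Let $\T^d=\R^d/2\pi\Z^d$ and $\hat g(\xi)=\sum_xg(x)e^{ix\cdot\xi}$. The spatial average of $\na_j\phi$ is translation invariant and odd under $\theta_{\e_j}$, so it vanishes by Lemma \ref{L22}. The spectral representation of the stationary curl free field $\na\phi$ therefore gives a measure $S$ on $\T^d-\{0\}$ such that
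\be\label{B2}
\Big\langle\Big|\sum_xg(x)\phi(x)\Big|^2\Big\rangle=\int|\hat g|^2\,dS
\ee
for all rapidly decreasing $g$ with $\hat g(0)=0$. In particular
\be\label{C2}
\int|e(\xi)|^2\,dS=\langle|\na\phi(0)|^2\rangle,\qquad e_j(\xi)=e^{i\xi_j}-1 .
\ee

Let $\mathcal P$ be the class of functions
\be\label{D2}
f(s)=\int_{[-1,1]}\frac{\ga(d\la)}{1-2\la\cos s+\la^2},\qquad0<s<\pi,
\ee
with $\ga$ a finite positive measure. The mass of $\ga$ is at most $2f(\pi/2)$, so $\mathcal P$ is closed under point-wise limits. The denominator equals $(e^{is}-\la)(e^{-is}-\la)$, and $|e^{is}-\la|\ge\sin s$. Hence for $f\in\mathcal P$,
\be\label{E2}
|f^{(j)}(s)|\le C_jf(s)/\sin^js,\qquad (1-\cos s)f(s)\ \text{ is nondecreasing}.
\ee
Put $\xi_\pi=(\pi,\dots,\pi)$. We write $\mathcal Z=\{0\}$ if the state is positive, and $\mathcal Z=\{0,\xi_\pi\}$ otherwise.

\begin{proposition}\label{P21}
On $\T^d-\mathcal Z$ one has $dS=(2\pi)^{-d}\hat G(\xi)d\xi$, where $\hat G$ is continuous and either strictly positive or identically zero. Moreover:

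(a) For each root $n$ and each $q\perp n$, the function $s\mapsto\hat G(q+sn)$ is in $\mathcal P$.

(b) If $\xi^0$ has distance $r>0$ from $\mathcal Z$, there are $d$ linearly independent roots $n$ such that $|(n\cdot\pa_\xi)^j\hat G|\le C_jr^{-j}\hat G$ for all $j\ge1$ and $|\xi-\xi^0|\le cr$. The constants depend only on $d$ and $j$.
\end{proposition}
\begin{proof}
For a small ball $B\subset n^\perp$, the map $(s,q)\mapsto q+sn$ embeds $(\R/2\pi\Z)\times B$ as a tube in $\T^d$. Suppose the tube avoids $0$. Take a real $\chi\in C_c^\infty(B)$ and a real polynomial $p$. Let $\hat g=p(e^{is})\chi(q)$ on the tube and $\hat g=0$ elsewhere. Then $g(x)=0$ for $n\cdot x<0$, so (\ref{A2}), (\ref{B2}) give
\be\label{F2}
\int p(e^{is})^2\chi(q)^2\,dS\ge0 .
\ee
The numbers $c_k=\int e^{iks}\chi^2dS$ are real, even in $k$ and bounded. By (\ref{F2}) and Hamburger's theorem, $c_k=\int\la^{|k|}\rho(d\la)$ for a positive measure $\rho$ on $[-1,1]$. The $s$ marginal of $\chi^2S$ is therefore a mixture of the Poisson kernels
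\be\label{G2}
P_\la(s)=\frac{1-\la^2}{1-2\la\cos s+\la^2},\qquad|\la|<1,
\ee
together with possible atoms at $0$ and $\pi$. Its density on $(0,\pi)$ is in $\mathcal P$.

Say that $n$ {\it moves} $\xi=q+sn$ if $s\notin\pi\Z$. Call $n$ {\it admissible} at $\xi$ if in addition the circle $\xi+\R n$ avoids $0$. For admissible $n$, mollify $S$ with bumps of the form $b(s)\chi(q)^2$ and use (\ref{E2}). Letting the bumps shrink, we obtain near $\xi$ the inequalities of distributions
\be\label{H2}
-CS\le(n\cdot\pa_\xi)S\le CS .
\ee

We claim that the admissible roots span $\R^d$ if $\xi\ne0,\xi_\pi$. If some $\xi_i\notin\pi\Z$, then $\e_i$ moves $\xi$, and for each $j\ne i$ so does one of $\e_i\pm\e_j$. Otherwise both of $\e_i\pm\e_j$ move $\xi$ whenever $\xi_i\ne\xi_j$. In either case the moving roots span. A moving root $n$ fails to be admissible only if $\xi=sn$ with $s\notin\pi\Z$, and this determines $n$ up to sign. If $n=\e_i$ then $\e_i\pm\e_j$ are admissible, and if $n=\e_i\pm\e_j$ then $\e_i,\e_j$ are. This proves the claim.

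Thus any mollification of $S$ satisfies $|\pa_\xi S_\ve|\le CS_\ve$ near $\xi$. It follows that $S$ has a locally Lipschitz density on $\T^d-\{0,\xi_\pi\}$, and that $|\pa_\xi\hat G|\le C\hat G$ locally. This set is connected, so $\hat G>0$ or $\hat G\equiv0$. Letting $\chi^2$ tend to a point mass gives (a) for circles which avoid $0$, and continuity gives it for the others.

For (b) it suffices by (\ref{E2}) to find $d$ independent roots with $|\sin s|\ge cr$. Near $0$, choose $i$ with $|\xi^0_i|$ maximal. Take $\e_i$ and, for each $j\neq i$, a root $\e_i\pm\e_j$ with $|\xi^0_i\pm\xi^0_j|\ge|\xi^0_i|$. The same choice works near $\xi_\pi$, since translation by $\xi_\pi$ changes $s$ by a multiple of $\pi$. Elsewhere we use compactness.

Finally, in a positive state (\ref{F2}) holds for $n=\e_i$ with an extra factor $e^{is}$. Then $\rho$ is carried by $[0,1]$. There is no atom at $s=\pi$, and $|f^{(j)}|\le C_jf$ on $[\pi/2,3\pi/2]$. The argument above therefore applies at $\xi_\pi$ with the roots $\e_1,\dots,\e_d$.
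\end{proof}

In \cite{cs} the Fourier transform of the averaged Green's function is written in terms of a matrix $q(\xi,\eta)$, and homogenization corresponds to the existence of its limit at the origin. The next theorem is our substitute for this.

\begin{theorem}\label{T21}
There is a constant $C$ depending only on $d$ such that
\be\label{I2}
\hat G(\xi)\le C\langle|\na\phi(0)|^2\rangle\,|\xi|^{-2},\qquad0<|\xi|\le1 .
\ee
If $\hat G\not\equiv0$ then $\hat G(\xi)/\hat G(|\xi|\e_1)\ra1$ as $\xi\ra0$. In all cases there exist finite limits
\be\label{J2}
\ka=\lim_{\xi\ra0}|\xi|^2\hat G(\xi),\qquad\ka'=\lim_{\xi\ra0}|\xi|^2\hat G(\xi_\pi+\xi).
\ee
\end{theorem}

We need the flat tube theorem of Malgrange and Zerner, in a form which has a short proof.

\begin{lem}\label{L23}
Let $B(x,y)$ be continuous on $\R^2$. Suppose that in each variable, the other being real, it extends analytically to the strip $|\Im z|<\pi/2$ with modulus at most $A$. Then $B$ extends analytically to $|\Im x|+|\Im y|<\pi/2$ with the same bound.
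\end{lem}
\begin{proof}
Shift the contour in one variable at a time. The Fourier transform of $Be^{-x^2-y^2}$ is then seen to be $O(\exp[-c\max(|p_1|,|p_2|)])$ for every $c<\pi/2$, and Fourier inversion gives the extension. If $|w|>A$ the same applies to $1/(B-w)$. Hence the extension omits the value $w$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T21}]
We may assume $\hat G>0$. By Proposition \ref{P21}(b),
\be\label{K2}
|\pa_\xi\log\hat G(\xi)|\le C/|\xi|,\qquad0<|\xi|\le1 .
\ee
With (\ref{E2}) this gives $\hat G(\xi)\le C\hat G(|\xi|\e_1)\le C|\xi|^{-2}\hat G(\e_1)$. By (\ref{K2}) again, $\hat G(\e_1)\le CS(1/2\le|\xi|\le1)$. So (\ref{I2}) follows from (\ref{C2}).

By (\ref{K2}), any sequence $\ve\ra0$ has a subsequence along which $\hat G(\ve\xi)/\hat G(\ve\e_1)$ converges locally uniformly on $\R^d-\{0\}$ to a function $F>0$. We must show that $F$ is radial. For $f\in\mathcal P$,
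\[
\cos^2(s/2)f(s)=\int\frac{\ga(d\la)}{(1-\la)^2+(1+\la)^2\tan^2(s/2)} .
\]
In the strip $0<\Re s<\pi$ we have $\tan^2(s/2)\notin(-\infty,0]$. The right side is therefore analytic there and omits $(-\infty,0]$, so its principal logarithm has imaginary part at most $\pi$ in modulus. Let $B=\exp[i\log F]$. After rescaling, Vitali's theorem shows that for every root $n$ and $q\perp n$,
\be\label{L2}
s\mapsto B(q+sn)\ \text{ extends analytically to $\Re s>0$, with modulus at most $e^\pi$.}
\ee

Fix $r>0$ and $\xi'\perp\e_1,\e_2$. Put $u(\vartheta)=\e_1\cos\vartheta+\e_2\sin\vartheta$ and $\Theta(\vartheta)=B(\xi'+ru(\vartheta))$. If $\vartheta_0\in(\pi/4)\Z$, then $u(\vartheta_0)$ and $u(\vartheta_0+\pi/2)$ are positive multiples of orthogonal roots. By (\ref{L2}), Lemma \ref{L23} applies to
\[
(x,y)\mapsto B\big(\xi'+e^xu(\vartheta_0)+e^yu(\vartheta_0+\pi/2)\big).
\]
For $\vartheta=a+ib$ with $0<a<\pi/2$ we have
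\begin{align*}
|\arg\cos\vartheta|&=\arctan(\tan a\,\tanh|b|)<a,\\
|\arg\sin\vartheta|&=\arctan(\cot a\,\tanh|b|)<\pi/2-a .
\end{align*}
We may therefore substitute $x=\log(r\cos\vartheta)$ and $y=\log(r\sin\vartheta)$. This extends $\Theta$ analytically to the strip $\vartheta_0<\Re\vartheta<\vartheta_0+\pi/2$, with modulus at most $e^\pi$.

These strips cover $\C$, and the extensions agree on overlaps since they agree on real intervals. By Liouville's theorem $\Theta$ is constant. As $\log F$ is continuous, $F$ is invariant under rotations of the $(\e_1,\e_2)$ plane. The same holds for the other coordinate planes, so $F$ is radial.

By (\ref{E2}), $s^2\hat G(s\e_1)$ has a finite limit as $s\ra0$. With isotropy this gives the limit $\ka$. The class $\mathcal P$ is invariant under $s\mapsto\pi-s$, so $\hat G(\xi_\pi+\cdot)$ also satisfies Proposition \ref{P21}(a) and (\ref{K2}). The same proof then gives the limit $\ka'$.
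\end{proof}

\section{Point-wise estimates in configuration space}
Let $\phi$ be a height function of a mirror state. If $d\ge3$, then $S$ is finite by (\ref{C2}), (\ref{I2}). Hence $\phi(x)$ minus the average of $\phi$ over a large cube converges in $L^2$. The limit is a stationary version of $\phi$, with two point function $G(x)=\int e^{ix\cdot\xi}dS$. If $d=2$ then $G(x)=\int(e^{ix\cdot\xi}-1)dS$.

\begin{proposition}\label{P31}
The statements (\ref{D1}), (\ref{E1}), (\ref{F1}) hold, with $\ka,\ka'$ given by (\ref{J2}) and $b=S(\{\xi_\pi\})$. If the state is positive then (\ref{G1}) holds.
\end{proposition}
\begin{proof}
We have $\langle[\phi(x)-\phi(0)]^2\rangle=2\int(1-\cos x\cdot\xi)dS$. So (\ref{D1}) follows from (\ref{C2}), (\ref{I2}), and (\ref{E1}) from (\ref{C2}), (\ref{J2}).

For the remaining statements let
\[
R(\xi)=\hat G(\xi)-\ka|e(\xi)|^{-2}-\ka'|e(\xi-\xi_\pi)|^{-2},
\]
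and note that $b=\ka'=0$ in a positive state. We have to prove that
\be\label{A3}
\int_{\T^d}e^{ix\cdot\xi}e(\xi)^\al R(\xi)\,d\xi=o(|x|^{-k}),\qquad k=d-2+|\al|>0,
\ee
where $\al=0$ unless the state is positive.

Take a smooth partition of unity on $\T^d-\mathcal Z$ which has, for each dyadic $r$, boundedly many pieces at distance comparable to $r$ from $\mathcal Z$. We require each piece to be supported in a ball as in Proposition \ref{P21}(b), with $j$th derivatives $O(r^{-j})$. By (\ref{J2}), such a piece contributes at most $\ve(r)r^k$ to (\ref{A3}), where $\ve(r)$ is bounded and tends to $0$ with $r$. One of the $d$ roots attached to the ball satisfies $|n\cdot x|\ge c|x|$. Integrating by parts $k+1$ times in that direction bounds the contribution also by $Cr^k(r|x|)^{-k-1}$. Thus $|x|^k$ times the integral is at most
\[
C\sum_{r\ {\rm dyadic}}\min\big\{\ve(r)(r|x|)^k,\ (r|x|)^{-1}\big\}.
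\]
For any $A>1$ the terms with $r|x|>A$ sum to at most $C/A$. The sum of the other terms tends to $0$ as $|x|\ra\infty$.
\end{proof}

\section{Central Limit Theorem}
This section is devoted to the following result.

\begin{theorem}\label{T41}
Let $\phi$ be a height function of an ergodic mirror state, and let $\ka$ be given by (\ref{J2}). Then (\ref{C1}) holds. If $d\ge3$ then (\ref{H1}) holds for the stationary version of $\phi$.
\end{theorem}

We shall sum over one coordinate at a time. Each step uses a version of the theorem of \cite{kv} for triangular arrays. Let $Z$ be a stationary reversible chain with transition operator $T$, and let $U^L_k=U^L(Z_k,Z_{k+1})$ be square integrable with values in $\R^r$. Put $\beta_L=\langle U_0^L\mid Z_0\rangle$. Let $\rho_L$ be the sum of the spectral measures of the components of $\beta_L$ for the self-adjoint operator $T$, and set
\[
I_L(\del)=\int_{(1-\del,1]}\frac{\rho_L(d\la)}{1-\la}.
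\]

\begin{lem}\label{L41}
Suppose that:

(i) $\lim_{\del\ra0}\limsup_{L\ra\infty}I_L(\del)=0$.

(ii) The finite dimensional distributions and second moments of $U^L$ converge to those of a stationary sequence $U$. This sequence is ergodic under odd powers of the shift, and the second moment matrix of $M^{-1/2}\sum_{k=1}^MU_k$ tends to $\Sigma$ as $M\ra\infty$.

Then for any Schwartz function $b:\R\ra\R^r$, the sum $L^{-1/2}\sum_kb(k/L)\cdot U^L_k$ converges in law to $N(0,\sigma^2)$, where $\sigma^2=\int b\cdot\Sigma b$.
\end{lem}
\begin{proof}
For odd $M$ define
\[
\bar U_i=M^{-1/2}\sum_{k=iM}^{iM+M-1}U^L_k,\qquad X_i=(M/L)^{1/2}\,b(iM/L)\cdot\bar U_i .
\]
First fix $M$. By (ii) the variables $|\bar U_0|^2$ are uniformly integrable in $L$, so $\langle\max_iX_i^2\rangle\ra0$. By the ergodic theorem for $U$, the average of $\bar U_i\otimes\bar U_i$ over $J$ consecutive values of $i$ tends in $L^1$ to a constant matrix $\Sigma_M$, as $L\ra\infty$ and then $J\ra\infty$. Stationarity now gives $\sum_iX_i^2\ra\int b\cdot\Sigma_Mb$ in $L^1$. Since $\Sigma_M\ra\Sigma$, we can let $M=M_L\le\sqrt L$ tend to infinity so slowly that
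\be\label{A4}
\langle\max_iX_i^2\rangle\ra0,\qquad\sum_iX_i^2\ra\sigma^2\ \text{ in }L^1 .
\ee

Put $\del=M^{-1/4}$, so that $I_L(\del)\ra0$ by (i). By the spectral theorem $\beta_L=\beta'+(1-T)u$, where $\beta'=1_{(1-\del,1]}(T)\beta_L$ and $\|u\|_2\le C/\del$. Then
\be\label{B4}
U^L_k=D_k+\beta'(Z_k)+u(Z_k)-u(Z_{k+1}),
\ee
where $D_k=U_k^L-\beta_L(Z_k)+u(Z_{k+1})-Tu(Z_k)$ are martingale differences of norm at most $C/\del$. The spectral density of $\beta'(Z_k)$ is at most $2I_L(\del)$, because $P_\la\le2/(1-\la)$. Hence
\be\label{C4}
\Big\|\sum_kc_k\cdot\beta'(Z_k)\Big\|_2^2\le2I_L(\del)\sum_k|c_k|^2 .
\ee

Define $\bar D_i,X_i'$ from $D$ as $\bar U_i,X_i$ were defined from $U^L$. By (\ref{B4}), (\ref{C4}),
\[
\|\bar D_i-\bar U_i\|_2\le C\big[I_L(\del)^{1/2}+M^{-1/4}\big]\ra0 .
\]
So $\sum_i\langle(X_i-X_i')^2\rangle\ra0$, and the martingale differences $X_i'$ also satisfy (\ref{A4}). These are the hypotheses of McLeish's theorem \cite[Theorem 2.3]{mc}, which gives $\sum_iX_i'\Rightarrow N(0,\sigma^2)$. Finally, (\ref{B4}), (\ref{C4}) and summation by parts show that the sum in the lemma differs from $\sum_iX_i'$ in $L^2$ by at most
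\[
C\big[I_L(\del)^{1/2}+\del^{-1}L^{-1/2}+\del^{-1}M/L\big]\ra0 .\qedhere
\]
\end{proof}

Let $\mathcal A_j$ be the space of real Schwartz functions on $\R^j$ with compactly supported Fourier transform, and $\mathcal A_0=\R$. For $0\le j\le d-1$ we set
\[
W_L(x,a)=L^{-j/2}\sum_{y\in\Z^j}a(y/L)\na_1\phi(x,y),\qquad x\in\Z^{d-j},\ a\in\mathcal A_j .
\]
In the region $|\xi_d|\le1$ the field $\na_1\phi$ has spectral density $\Gamma(\xi)=|e_1(\xi)|^2\hat G(\xi)$. By \S2 this function is bounded there, and continuous away from $0$. Poisson summation therefore gives, for $j\ge1$,
\be\label{D4}
\lim_{L\ra\infty}\langle W_L(x,a)W_L(x',a')\rangle=(a,a')\int_{\T^{d-j}}e^{ip\cdot(x-x')}\Gamma(p,0)\frac{dp}{(2\pi)^{d-j}} .
\ee

\begin{lem}\label{L42}
For $1\le j\le d-1$ the variables $W_L(x,a)$, $a\in\mathcal A_j$, converge jointly in law to centered Gaussian variables with covariance (\ref{D4}).
\end{lem}
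\begin{proof}
We pass from $j$ to $j+1$, where $0\le j\le d-2$. By (\ref{D4}) and density it suffices to consider a finite sum
\[
\sum_{l=1}^rW_L(x^l,b^l\otimes a^l)=L^{-1/2}\sum_kb(k/L)\cdot U_k^L,\qquad U^L_k=\big(W_L((x^l,k),a^l)\big)_{l\le r},
\]
with $b^l\in\mathcal A_1$ and $a^l\in\mathcal A_j$. We use the chain in the direction $\e_{d-j}$. As this direction is not $\e_1$, the vector $U^L_k$ is a function of $Z_k$, and $\beta_L=U_0^L$.

For $|s|\le1$ the spectral densities of the components of $U^L$ add up to
\[
f_L(s)=\sum_l\int L^j|\hat a^l(Lq)|^2\,\Gamma(p,s,q)\,\frac{dp\,dq}{(2\pi)^{d-1}},\qquad p\in\T^{d-j-1},\ q\in\R^j .
\]
The variable $p$ has at least one component. By dominated convergence $\int\Gamma(p,s,q)dp$ is continuous near $(s,q)=0$, so the $f_L$ are equicontinuous at $0$. On the other hand $\rho_L(\{1\})=0$ and $f_L(s)=\int P_\la(s)\rho_L(d\la)$, which holds also at $s=0$ by monotone and dominated convergence. For small $\del$ the difference $P_\la(0)-P_\la(\del)$ is at least $c/(1-\la)$ if $\la>1-\del$, and at least $-C\del^2$ for all $\la$. Thus
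\[
cI_L(\del)\le f_L(0)-f_L(\del)+C\del^2,
\]
which gives condition (i) of Lemma \ref{L41}.

If $j=0$ then $U^L$ does not depend on $L$, and it is ergodic under odd powers of the shift by Lemma \ref{L22}. If $j\ge1$ it converges by induction to a Gaussian sequence. That sequence has a spectral density by (\ref{D4}), so it is mixing. In both cases the matrix spectral density is continuous at $0$, and Fej\'er's theorem gives the limit $\Sigma$. So (ii) holds, and Lemma \ref{L41} gives a Gaussian limit whose variance agrees with (\ref{D4}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T41}]
It remains to sum in the direction $\e_1$. Let $a\in\mathcal A_{d-1}$ have Fourier transform vanishing near $0$, and let $\Lambda$ be the Fourier multiplier $|q|$ on $\R^{d-1}$. For large $L$ the weights in
\[
\phi_k(a)=L^{-(d-1)/2}\sum_{y\in\Z^{d-1}}a(y/L)\phi(k,y)
\]
add up to zero. So $\phi_k(a)$ is a function of the $k$th layer, and $\langle\phi_k(a)^2\rangle=O(L)$ by (\ref{I2}). We apply Lemma \ref{L41} to a vector whose components are
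\be\label{E4}
U_k^L=\phi_{k+1}(a)-\phi_k(a)+L^{-1}\phi_k(\Lambda a),\qquad a=a^1,\dots,a^r .
\ee
The last term tends to $0$ in $L^2$, and the rest is $W_L(k,a)$. Since $\Gamma(s,0)\ra\ka$ as $s\ra0$, Lemma \ref{L42} gives condition (ii) with $\Sigma_{ll'}=\ka(a^l,a^{l'})$.

To check (i), fix a small $q\ne0$ and let $\ga_q$ be the measure in (\ref{D2}) for $\hat G(\cdot,q)$. With $t=1-\la$ and $v=2-2\cos s$,
\be\label{F4}
\hat G(s,q)=H_q(v)=\int\frac{\ga_q(d\la)}{t^2+(1-t)v} .
\ee
This function is continuous on the whole circle. Hence $\ga_q$ has no atoms at $\pm1$, and the Fourier coefficients of $\hat G(\cdot,q)$ are $\int\la^{|k|}(1-\la^2)^{-1}d\ga_q$. Each component of $\beta_L$ has the form $\beta=(T-1)\phi_0(a)+L^{-1}\phi_0(\Lambda a)$. It follows that for $k\ge0$,
\[
\langle\beta\ T^k\beta\rangle=\int L^{d-1}|\hat a(Lq)|^2\int\la^k\,\frac{(t-|q|)^2}{1-\la^2}\,\ga_q(d\la)\,\frac{dq}{(2\pi)^{d-1}} .
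\]
These moments determine $\rho_L$. So (i) will follow from
\be\label{G4}
\lim_{\del\ra0}\limsup_{q\ra0}\int_{t<\del}(1-|q|/t)^2\,d\ga_q=0 .
\ee
We use the elementary inequality
\be\label{H4}
\Big(1-\frac{|q|}t\Big)^2\le\frac{(t^2-|q|^2)^2}{t^2(t^2+|q|^2)}=\frac{|q|^2}{t^2}+1-\frac{4|q|^2}{t^2+|q|^2}.
\ee
The mass of $\ga_q$ is at most $2\hat G(\pi/2,q)\le C$. For $|q|<\del/2$, (\ref{F4}) therefore gives
\begin{gather*}
\int_{t<\del}\frac{|q|^2}{t^2}\,d\ga_q\le|q|^2H_q(0),\qquad\int_{t<\del}d\ga_q\le(\del^2+\del)H_q(\del),\\
\int_{t<\del}\frac{|q|^2}{t^2+|q|^2}\,d\ga_q\ge(1-\del)|q|^2H_q(|q|^2)-C|q|^2/\del^2 .
\end{gather*}
Let $q\ra0$ and then $\del\ra0$. By (\ref{J2}) the three right sides tend to $\ka$, $\ka$ and $\ka/2$; this is where isotropy is used. So (\ref{H4}) implies (\ref{G4}).

Take $b^1,\dots,b^r\in\mathcal A_1$, and put $c=\sum_lb^l\otimes a^l$ and $g=(-\pa_1+\Lambda)c$. Summation by parts shows that $L^{-1/2}\sum_kb(k/L)\cdot U_k^L$ differs from $Y_L(g)$ by $O(1/L)$ in $L^2$. Here $Y_L(g)$ is defined also for $d=2$, since its weights add up to zero. By Lemma \ref{L41} it converges to a centered Gaussian variable of variance $\ka\|c\|_2^2=\ka\|g\|_{-1}^2$.

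The functions $c$ are dense in $L^2(\R^d)$, so the functions $g$ are dense for the norm $\|\cdot\|_{-1}$. By (\ref{B2}), (\ref{I2}), (\ref{J2}) and Poisson summation,
\[
\lim_{L\ra\infty}\langle[X_L(f)-Y_L(g)]^2\rangle=\ka\|{\rm div}f+g\|_{-1}^2 ;
\]
the region $|\xi|\ge1$ does not contribute, because $f,g$ are smooth. This proves (\ref{C1}). The same approximation proves (\ref{H1}) when $d\ge3$.
\end{proof}

\section{Compact Spin Environment}
A {\it nearest neighbor model} consists of a compact metric space $E$, a finite nonzero single site measure on $E$, and a continuous symmetric bond weight $w:E\times E\ra(0,\infty)$. We normalize $w\le1$ and write $p(w)$ for the pressure.

We use some standard facts about bounded continuous interactions of finite range \cite{ge,si}. The pressure is the same along all van Hove sequences of tori. Translation invariant Gibbs states are tangent to it, and their ergodic components are Gibbs states. If the interactions converge, weak limits of Gibbs states are Gibbs states.

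\begin{theorem}\label{T51}
Every nearest neighbor model has a Gibbs state which is a mirror state and satisfies
\be\label{A5}
\big\langle w(\om(0),\om(\e_1))^{-2^{-d}}\big\rangle\le\exp[p(\sqrt w)-p(w)].
\ee
If $w$ is a positive definite kernel, the state can be taken to be positive.
\end{theorem}

Call a limit of the Gibbs measures on the tori $(\Z/2L\Z)^d$ a {\it periodic state}. Such a state has all the lattice symmetries. The first lemma compares it with states in $\mathcal R_n$, but only for observables which live in the plane $n^\perp$.

\begin{lem}\label{L51}
Let $\mu$ be a periodic state, $n$ a root, and $A$ a continuous function of finitely many spins in $n^\perp$. There is a Gibbs state $\nu\in\mathcal R_n$ with $\nu(A)\le\mu(A)$.
\end{lem}
\begin{proof}
Multiply the Gibbs weight by $\exp[-t\sum_x\tau_xA]$, $t>0$, and let $p_t$ be the resulting pressure. Let $\nu_t$ be a limit of the perturbed measures along any van Hove sequence of tori. Jensen's inequality gives
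\[
-t\mu(A)\le p_t-p_0\le-t\nu_t(A),
\]
so $\nu_t(A)\le\mu(A)$. We choose the tori so that $\nu_t\in\mathcal R_n$. Note that $\tau_xA$ lives in a single plane parallel to $n^\perp$, and that $\theta_n\tau_xA=\tau_{\theta_nx}A$.

If $n=\e_1-\e_2$, use the periods $L(\e_1-\e_2)$, $L(\e_1+\e_2)$, $L\e_3,\dots,L\e_d$. Then $n\cdot x$ is defined modulo $2L$, and $\theta_n$ fixes each site with $n\cdot x\in\{0,L\}$. Given the spins at those sites, the two remaining halves are independent and their laws are mirror images. This gives (\ref{A2}).

If $n=\e_1$, first let the period in the direction $\e_1$ tend to infinity. The transfer kernel is symmetric, continuous and strictly positive. By the Perron-Frobenius theorem the layers converge to a stationary reversible chain. Then let the other periods tend to infinity and use Lemma \ref{L21}.

The other roots are treated in the same way. We take for $\nu$ a limit of $\nu_t$ as $t\ra0$.
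\end{proof}

We next enlarge the model so that observables in the plane can measure the field away from it. A {\it pinned graph} is a finite connected graph $\mathsf H$ with at least one edge and no loops, together with the following data. Each vertex $v$ carries a continuous function $f_v:E\ra\R$. Each vertex in a nonempty set of {\it pinned} vertices carries a site $x_v\in n^\perp$. Multiple edges are allowed. As in the theory of graph homomorphisms \cite{fls}, we set
\be\label{B5}
P_{\mathsf H}(\om)=\sum_\psi\prod_vf_v\big(\om(\psi(v))\big).
\ee
The sum is over maps $\psi$ from the vertices to $\Z^d$ which send edges to bonds and satisfy $\psi(v)=x_v$ for pinned $v$. By a {\it polynomial} we mean a finite sum of finite products of continuous single site functions.

\begin{lem}\label{L52}
If $K$ is a polynomial then $K+\theta_nK$ is a finite linear combination of functions $P_{\mathsf H}$.
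\end{lem}
\begin{proof}
We may take $K=\prod_{v\in Q}f_v(\om(v))$, where $Q=[-R,R]^d\cap\Z^d$ and $R\ge1$. Let $\psi:Q\ra\Z^d$ be injective and send bonds to bonds. Then $\psi$ sends plaquettes to plaquettes. So $\psi(v+\e_i)-\psi(v)$ depends only on $i$ and $v_i$, and these unit vectors are orthogonal for different $i$. For each $i$ they therefore lie on one axis, and by injectivity they are equal. Thus $\psi$ is an isometry. If it fixes the points of $Q\cap n^\perp$, it is the identity or $\theta_n$.

Hence $K+\theta_nK$ is the sum (\ref{B5}) for the graph $Q$ pinned on $Q\cap n^\perp$, restricted to injective maps. Impose injectivity by the factor $\prod_{\{v,v'\}}(1-1_{\psi(v)=\psi(v')})$, and expand. Each term is, up to sign, a sum (\ref{B5}) for a quotient of $Q$. It vanishes if the quotient has a loop or identifies two pinned vertices.
\end{proof}

Given $\mathsf H$, we place at each site $x$ an Ising spin $\sigma^{v,e}(x)=\pm1$ for every vertex $v$ and edge $e\ni v$. Write
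\[
\sigma^v(x)=\prod_{e\ni v}\sigma^{v,e}(x),\qquad\sigma^e(x)=\sum_{v\in e}\sigma^{v,e}(x).
\]
We give these spins the uniform probability measure, and multiply the Gibbs weight by
\be\label{C5}
\exp\Big[\ve\sum_x\sum_{v\ {\rm not\ pinned}}f_v(\om(x))\sigma^v(x)+\ve\sum_{{\rm bonds}\ \{x,y\}}\sum_e\sigma^e(x)\sigma^e(y)\Big],\qquad\ve>0 .
\ee
The enlarged system is again a nearest neighbor model. Its bond weight is positive definite if $w$ is. Let $r$ be the number of edges plus the number of unpinned vertices, and put
\[
A_{\mathsf H}=\ve^{-r}\prod_{v\ {\rm pinned}}f_v(\om(x_v))\,\sigma^v(x_v).
\]
This observable lives in $n^\perp$.

\begin{lem}\label{L53}
For small $\ve$, every Gibbs state $\nu$ of the enlarged model satisfies $|\nu(A_{\mathsf H})-\nu(P_{\mathsf H})|\le C_{\mathsf H}\,\ve$.
\end{lem}
\begin{proof}
Conditionally on $\om$, the auxiliary spins have a Gibbs distribution for (\ref{C5}). By the high temperature expansion \cite{si} this distribution is unique for small $\ve$. Moreover the finite volume expectation of $\ve^rA_{\mathsf H}$ is analytic and bounded in a complex disc about $\ve=0$, uniformly in $\om$ and in the volume. It is thus enough to show that in large volumes its Taylor series begins with $\ve^rP_{\mathsf H}(\om)$.

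Expand the numerator of this expectation into monomials. For unpinned $v$, let $N_v$ be the number of factors $\sigma^v(x)$ in a monomial, and set $N_v=1$ for pinned $v$. For $e=\{v,v'\}$, let $N_e$ be the number of mixed factors $\sigma^{v,e}(x)\sigma^{v',e}(y)$. The monomial has average zero unless its degree in each species $\sigma^{v,e}$ is even, which means that $N_v+N_e$ is even whenever $v\in e$. As $\mathsf H$ is connected and has a pinned vertex, all $N_v$ and $N_e$ must be odd.

The lowest order is therefore $r$. At that order each $N_v$ and $N_e$ equals $1$ and there are no other factors. Let $\psi(v)$ be the site of the factor $\sigma^v$. The average is nonzero exactly when the factor for each $e=\{v,v'\}$ is $\sigma^{v,e}(\psi(v))\sigma^{v',e}(\psi(v'))$. The $r!$ orderings of the factors cancel the $1/r!$ from the exponential, so the coefficient is (\ref{B5}). The denominator equals $1$ at $\ve=0$.
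\end{proof}

\begin{proof}[Proof of Theorem \ref{T51}]
Let $K_1,K_2,\dots$ be polynomials dense in $C(\Om)$, and fix $J$. Apply Lemma \ref{L52} to every root $n$ and every $K_j$, $j\le J$. Attach to the model a separate system (\ref{C5}) for each of the finitely many graphs which arise. These systems do not interact once $\om$ is given, so Lemma \ref{L53} holds for each. Thus for each $n$ and $j\le J$ there is an observable $A$ in $n^\perp$ with
\be\label{D5}
\big|\nu(A)-\tfrac12\nu(K_j+\theta_nK_j)\big|\le C_J\ve
\ee
for all Gibbs states $\nu$ of the enlarged model.

Let $\mu_\ve$ be a periodic state of the enlarged model, and let $\nu$ be given by Lemma \ref{L51}. Both are $\theta_n$ invariant, and the $\om$ marginal of $\nu$ lies in $\mathcal R_n$. Applying (\ref{D5}) to both we obtain
\be\label{E5}
\mu_\ve(K_j)\ \ge\ \inf_{\nu'\in\mathcal R_n}\nu'(K_j)-2C_J\ve,\qquad j\le J .
\ee
Let $\mu$ be a limit of the $\om$ marginals of $\mu_\ve$, as first $\ve\ra0$ and then $J\ra\infty$. It is a translation invariant Gibbs state of the original model. By (\ref{E5}), $\mu(K)\ge\inf_{\mathcal R_n}\nu'(K)$ for all continuous $K$ and all $n$. Lemma \ref{L21} and the Hahn-Banach theorem give $\mu\in\mathcal R_n$. If $w$ is positive definite then the torus measures are reflection positive in the planes $x_i=-1/2$, and hence so is $\mu$.

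For (\ref{A5}) we use the chessboard estimate \cite{fils} on an even torus. It states that $\langle F\rangle\le\langle\prod_x\tau_xF\rangle^{1/(2L)^d}$ if $F\ge0$ is a reflection symmetric function of the spins in $\{0,1\}^d$. Take for $F$ the product of $w^{-2^{-d}}$ over the bonds of this cube. Each bond lies in $2^{d-1}$ cubes, so $\prod_x\tau_xF$ is the product of $w^{-1/2}$ over all bonds. Therefore $\mu_\ve(F)\le\exp[p(\sqrt w)-p(w)+C_J\ve]$, and (\ref{A5}) follows since $w\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T4}]
The critical Ising model has a unique Gibbs state \cite{ads}. By Theorem \ref{T51} it is a positive mirror state. It is ergodic with mean spin zero, so the measure $S$ of the spin field has mass $1$. Hence $\hat G\not\equiv0$, and Proposition \ref{P21} and Theorem \ref{T21} apply.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Apply Theorem \ref{T51} with an external field $hu$, $h>0$, and let $h\ra0$. This gives a Gibbs state at zero field which is a positive mirror state and has $\langle u\cdot\om(0)\rangle\ge m^*$. Every translation invariant Gibbs state at zero field has $|\langle\om(0)\rangle|\le m^*$. So almost every ergodic component has magnetization $m^*u$, and by Lemma \ref{L22} it is a positive mirror state. Fix such a component. Then $\phi=v\cdot\om$ has spatial average zero, and (\ref{G1}), (\ref{H1}) follow from Proposition \ref{P31} and Theorem \ref{T41}.

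The lower bound on $\ka$ is the usual Mermin-Wagner argument. For $f$ of finite support, let $\mathcal L$ generate the rotation of each $\om(x)$ through the angle $f(x)$ in the $(u,v)$ plane. Let $H$ be the Hamiltonian, including the factor $\beta$. Integration by parts gives $\langle\mathcal LF\rangle=\langle F\,\mathcal LH\rangle$, and in particular $\langle(\mathcal LH)^2\rangle=\langle\mathcal L^2H\rangle\le\beta\|\na f\|_2^2$. For $F=(\na f,\na\phi)$ we have $\langle\mathcal LF\rangle=m^*\|\na f\|_2^2$. So the Schwarz inequality yields
\[
\langle F^2\rangle\ge(m^*)^2\|\na f\|_2^2/\beta .
\]
If $f(x)=f_0(x/L)$ with $0\ne f_0\in C_c^\infty(\R^d)$, then $\langle F^2\rangle/\|\na f\|_2^2\ra\ka$ by (\ref{J2}).
\end{proof}

\section{Gradient Field Environment}
We obtain the state of Theorems \ref{T1} and \ref{T2} by wrapping the field around a large circle. The argument is written for real fields. For integer fields one replaces $\R$ by $\Z$ and Lebesgue measure by counting measure.

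\begin{proposition}\label{P61}
If $V$ satisfies (\ref{A1}), there is an ergodic mirror state with a height function $\phi$ whose law is a gradient Gibbs state, and
\be\label{A6}
\big\langle\exp[2^{-d}V(\na_1\phi(0))]\big\rangle<\infty .
\ee
If $e^{-V}$ is positive definite, the mirror state can be taken to be positive.
\end{proposition}
\begin{proof}
For $M=2^m$ consider the model on $\R/M\Z$ with Lebesgue measure and bond weight $w_M(\om(x)-\om(y))$, where
\[
w_M(t)=\sum_{k\in\Z}e^{-V(t+kM)} .
\]
This weight is positive definite if $e^{-V}$ is. By (\ref{A1}), $w_M\ra e^{-V}$ locally uniformly, and $w_M(t)\le C_j(1+|t|)^{-j}$ for $|t|\le M/2$ and every $j$. Adding a constant to $V$, we may assume $w_M\le1$.

Keeping only the bonds of a spanning tree gives $p(\sqrt{w_M})\le\log\int\sqrt{w_M}\le C$. Restricting all spins to $[0,1]$ gives $p(w_M)\ge-C$. Take the state of Theorem \ref{T51}, and for neighbors $x,y$ let $\eta(x,y)\in(-M/2,M/2]$ represent $\om(y)-\om(x)$. By (\ref{A5}),
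\be\label{B6}
\big\langle w_M(\eta(x,y))^{-2^{-d}}\big\rangle\le C
\ee
uniformly in $M$. In particular the variables $\eta(x,y)$ are tight.

Let $E=\prod_{j\ge1}\R/2^j\Z$, and let $\iota:\R\ra E$ be the injective map $\iota(t)=(t\bmod2^j)_j$. We map $\R/M\Z$ into $E$ by taking the residues with $j\le m$ and setting the other coordinates to $0$. Now pass to a subsequential limit of the joint law of $(\om,\eta)$. By Lemma \ref{L21} the law of $\om$ is a mirror state, which is positive if $e^{-V}$ is positive definite.

The sum of $\eta$ around a closed path is a multiple of $M$, so by tightness it vanishes in the limit. Hence $\eta$ is the gradient of a field $\phi$. We have $\om(y)-\om(x)=\iota(\phi(y)-\phi(x))$ for all $x,y$, so $\phi$ is a height function. Fatou's lemma and (\ref{B6}) give (\ref{A6}).

Let $f$ have finite support. Let $F$ be a continuous compactly supported function of the gradients on a finite set of bonds, which includes all those touching the support of $f$. We claim that
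\be\label{C6}
\langle F(\na\phi+\na f)\rangle=\Big\langle F(\na\phi)\exp\sum_{x,j}\big[V(\na_j\phi(x))-V(\na_j\phi(x)-\na_jf(x))\big]\Big\rangle .
\ee
For large $M$ this identity holds in the circle model with $-\log w_M$ in place of $V$, by the Gibbs property. It passes to the limit because $F$ has compact support. It says that in any finite set the conditional law of $\phi$, divided by the weight (\ref{B1}), is invariant under shifts of the field values. So the law of $\phi$ is a gradient Gibbs state.

Finally we pass to an ergodic component, using Lemma \ref{L22}. The laws of $\na\phi$ under the components form the ergodic decomposition of a translation invariant Gibbs state. Almost all of them are therefore Gibbs states, and almost all satisfy (\ref{A6}).
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Take the state of Proposition \ref{P61}. By (\ref{A1}), (\ref{A6}) all moments of $\na\phi$ are finite. Proposition \ref{P31} and Theorem \ref{T41} give every assertion except the positivity of $\ka$.

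Suppose then that the field is real and $V''\le C'(1+|V|)$. By (\ref{A6}), $A=\langle V''(\na_1\phi(0))_+\rangle$ is finite. Let $f\ne0$ have finite support, and condition on $\phi$ modulo multiples of $f$. The remaining coordinate $t$ has a density $e^{-W(t)}$ with
\[
W''=\sum_{x,j}V''(\na_j\phi(x))\,[\na_jf(x)]^2 .
\]
Integration by parts with a cutoff shows that the Fisher information $\int(W')^2e^{-W}$ is at most $\int(W'')_+e^{-W}$. The Cram\'er-Rao inequality bounds the conditional variance of $t$ below by the reciprocal of this quantity. Now $F=(\na f,\na\phi)$ equals $t\|\na f\|_2^2$ plus a conditioned quantity. Averaging with Jensen's inequality, we obtain
\[
\langle F^2\rangle\ge\|\na f\|_2^4\big/\langle(W'')_+\rangle\ge\|\na f\|_2^2/A .
\]
Taking $f(x)=f_0(x/L)$ and letting $L\ra\infty$ gives $\ka\ge1/A>0$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{adc} M. Aizenman and H. Duminil-Copin, {\it Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models}, Ann. of Math. {\bf 194} (2021).
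\bibitem{ads} M. Aizenman, H. Duminil-Copin and V. Sidoravicius, {\it Random currents and continuity of Ising model's spontaneous magnetization}, Comm. Math. Phys. {\bf 334} (2015).
\bibitem{bo} T. Balaban and M. O'Carroll, {\it Low temperature properties for correlation functions in classical $N$-vector spin models}, Comm. Math. Phys. {\bf 199} (1999).
\bibitem{bk} M. Biskup and R. Koteck\'y, {\it Phase coexistence of gradient Gibbs states}, Probab. Theory Related Fields {\bf 139} (2007).
\bibitem{bs} M. Biskup and H. Spohn, {\it Scaling limit for a class of gradient fields with nonconvex potentials}, Ann. Probab. {\bf 39} (2011).
\bibitem{bll} H. Brascamp, E. Lieb and J. Lebowitz, {\it The statistical mechanics of anharmonic lattices}, Bull. Inst. Internat. Statist. {\bf 46} (1975).
\bibitem{bflls} J. Bricmont, J.-R. Fontaine, J. Lebowitz, E. Lieb and T. Spencer, {\it Lattice systems with a continuous symmetry II. Decay of correlations}, Comm. Math. Phys. {\bf 78} (1981).
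\bibitem{beg} J. Bros, H. Epstein and V. Glaser, {\it On the connection between analyticity and Lorentz covariance of Wightman functions}, Comm. Math. Phys. {\bf 6} (1967).
\bibitem{bcs} S. Buchholz, C. Cotar and F. Schweiger, {\it Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field}, arXiv:2608.14526.
\bibitem{cf} J. Conlon and A. Fahim, {\it Strong convergence to the homogenized limit of parabolic equations with random coefficients}, Trans. Amer. Math. Soc. {\bf 367} (2015).
\bibitem{cs} J. Conlon and T. Spencer, {\it Strong convergence to the homogenized limit of elliptic equations with random coefficients}, Trans. Amer. Math. Soc. {\bf 366} (2014); arXiv:1101.4914.
\bibitem{cd} C. Cotar and J.-D. Deuschel, {\it Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 48} (2012).
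\bibitem{dw} P. Dario and W. Wu, {\it Massless phases for the Villain model in $d\ge3$}, Ast\'erisque {\bf 447} (2024).
\bibitem{dklm} H. Duminil-Copin, K. Kozlowski, P. Lammers and I. Manolescu, {\it Gaussian free field convergence of the six-vertex model with $-1\le\Delta\le-1/2$}, preprint.
\bibitem{fls} M. Freedman, L. Lov\'asz and A. Schrijver, {\it Reflection positivity, rank connectivity, and homomorphism of graphs}, J. Amer. Math. Soc. {\bf 20} (2007).
\bibitem{fils} J. Fr\"ohlich, R. Israel, E. Lieb and B. Simon, {\it Phase transitions and reflection positivity I}, Comm. Math. Phys. {\bf 62} (1978).
\bibitem{fss} J. Fr\"ohlich, B. Simon and T. Spencer, {\it Infrared bounds, phase transitions and continuous symmetry breaking}, Comm. Math. Phys. {\bf 50} (1976).
\bibitem{fs} J. Fr\"ohlich and T. Spencer, {\it On the statistical mechanics of classical Coulomb and dipole gases}, J. Stat. Phys. {\bf 24} (1981).
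\bibitem{gk} K. Gaw\c{e}dzki and A. Kupiainen, {\it Block spin renormalization group for dipole gas and $(\nabla\phi)^4$}, Ann. Physics {\bf 147} (1983).
\bibitem{ge} H.-O. Georgii, {\it Gibbs Measures and Phase Transitions}, de Gruyter, 1988.
\bibitem{kv} C. Kipnis and S. R. S. Varadhan, {\it Central limit theorem for additive functionals of reversible Markov processes and applications to simple exclusions}, Comm. Math. Phys. {\bf 104} (1986).
\bibitem{mp} A. Magazinov and R. Peled, {\it Concentration inequalities for log-concave distributions with applications to random surface fluctuations}, Ann. Probab. {\bf 50} (2022).
\bibitem{mc} D. McLeish, {\it Dependent central limit theorems and invariance principles}, Ann. Probab. {\bf 2} (1974).
\bibitem{ns} A. Naddaf and T. Spencer, {\it On homogenization and scaling limit of some gradient perturbations of a massless free field}, Comm. Math. Phys. {\bf 183} (1997).
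\bibitem{po} K. Pohlmeyer, {\it The Jost-Schroer theorem for zero-mass fields}, Comm. Math. Phys. {\bf 12} (1969).
\bibitem{se} M. Sellke, {\it Localization of random surfaces with monotone potentials and an FKG-Gaussian correlation inequality}, arXiv:2402.18737.
\bibitem{si} B. Simon, {\it The Statistical Mechanics of Lattice Gases, Vol. I}, Princeton University Press, 1993.
\bibitem{vo} D. Voln\'y, {\it A central limit theorem for fields of martingale differences}, C. R. Math. Acad. Sci. Paris {\bf 353} (2015).
\end{thebibliography}

\end{document}
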